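\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\div{\operatorname{div}}
\def\Def{\operatorname{Def}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\id{\mathrm{id}}
\def\bH{\mathbb H}
\def\bP{\mathbb P}
\def\bR{\mathbb R}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\cW{\mathcal W}
\def\cY{\mathcal Y}
\def\rO{\mathrm O}
\def\p{\partial}
\def\ve{\varepsilon}

\title[The optimal Sobolev range on a moving domain]{The optimal Sobolev range for the 2-dimensional Navier-Stokes equations on a moving domain with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

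\begin{document}

\begin{abstract}
We prove that the planar free boundary Navier-Stokes equations with surface tension are locally well-posed for velocities in $H^s$ and boundaries in $H^{(3+s)/2}$, for every $0<s\le1$, and in the scaling critical class $B^0_{2,1}\times B^{3/2}_{2,1}$. The data need not be small or compatible. The result fails at $s=0$: an arbitrarily small amount of kinetic energy can make any smooth drop intersect itself in an arbitrarily short time.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}
\subsection{The equations}
A viscous incompressible fluid occupying a bounded region $\Omega(t)\subset\bR^2$ has a velocity $u$ and a pressure $p$ which satisfy
\begin{subequations}\label{NS}
\begin{alignat}{2}
u_t+(u\cdot\nabla)u+\nabla p&=\Delta u,\qquad \div u=0\qquad&&\text{in }\Omega(t),\\
(\Def u-pI)n&=\sigma \mathrm Hn,\qquad \mathcal V=u\cdot n\qquad&&\text{on }\p\Omega(t),\\
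(u,\Omega(t))&=(u_0,\Omega)&&\text{at }t=0.
\end{alignat}
\end{subequations}
Here $\Def u=\nabla u+\nabla u^T$ and $\sigma\ge0$ is the surface tension. The boundary has outward normal $n$, curvature $\mathrm H$ (negative for a disc) and normal velocity $\mathcal V$. The dilation
\begin{equation}\label{scaling}
u^\rho(t,x)=\rho u(\rho^2t,\rho x),\qquad \Omega^\rho(t)=\rho^{-1}\Omega(\rho^2t)
\end{equation}
preserves \eqref{NS}, with $\sigma$ replaced by $\rho\sigma$. The critical Sobolev spaces are therefore $L^2$ for the velocity and $H^{3/2}$ for the boundary.

\subsection{Some prior results}
Local solvability of \eqref{NS} with $\sigma>0$ goes back to Solonnikov \cite{Sol}. See \cite{CS1} for an energy method with $u_0\in H^2$, and \cite{PS,Sh} for maximal regularity in $L^p$ spaces. These theories impose the compatibility condition
\begin{equation}\label{compat}
(\Def u_0\,n)_{\rm tan}=0\quad\text{on }\p\Omega .
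\end{equation}
Cheng, Lin and Su \cite{CLS} removed it. They treat $u_0\in H^1$ and a boundary given by an $H^2$ height function, small in $H^{1.7}$, over a smooth curve. We know of no earlier well-posedness theorem for $\sigma>0$ at lower Sobolev regularity. For $\sigma=0$, theories based on maximal $L^1$ regularity have been developed in and near the half-space by Danchin, Hieber, Mucha and Tolksdorf \cite{DHMT}, Ogawa and Shimizu \cite{OS}, and Shibata and Watanabe \cite{SW}, and they reach critical Besov spaces. Our use of Lagrangian coordinates and of $L^1$ norms in time follows these works.

Self-intersections of the boundary, called splashes, were constructed in \cite{CCFGG,CS2} for $\sigma=0$ and by Giga and Gu \cite{GG} for $\sigma>0$. In these constructions the initial boundary is already close to touching itself.

The class used in \cite{CLS} is the point $s=1$ of the scale $H^s\times H^{(3+s)/2}$. On a fixed planar domain the Navier-Stokes equations are well-posed in $L^2$, so one might expect to reach $s=0$. We show that every $s\in(0,1]$ is admissible, as is the critical Besov space with summation index $1$ (Theorem \ref{thm:WP}). We also show that $s=0$ is not: on every smooth domain, the velocities which splash before a prescribed positive time are dense among all divergence-free fields in $L^2$ (Theorem \ref{thm:IP}).

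\subsection{The difficulties}
An unbounded velocity makes the transport of a height function hard to treat as a perturbation. Lagrangian coordinates remove the transport, but surface tension does not smooth the Lagrangian parametrization. It does smooth the tangent angle, so we take the derivative of that angle as an additional unknown.

The failure at $s=0$ is a nonlinear effect. A sum of $N$ eddies of widely separated sizes, each of $L^2$ norm $A/N$, has norm about $A/\sqrt N$, yet it produces a total strain of order $A$ at a boundary point. Large deformation from a small critical norm is the idea used by Bourgain and Li \cite{BL} for the Euler equations. Here the strain compresses the surface and amplifies a small wrinkle, on a scale so small that surface tension has no time to act. To follow the wrinkle up to self-intersection, we use rational Stokes flows of the kind found by Hopper \cite{Ho} and Richardson \cite{Ri}, together with the conserved quantities of Cummings, Howison and King \cite{CHK}. Such flows can end in a cusp \cite{HR}, and we need one that overlaps first.

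\subsection{Outlines}
Section \ref{sec:Lag} reformulates the equations, and Section \ref{sec:pre} collects the linear tools. The main theorems are stated in Section \ref{sec:main}. We construct solutions in Section \ref{sec:con}, propagate Sobolev regularity in Section \ref{sec:Sob}, and construct the splash in Section \ref{sec:splash}. The appendices contain the elliptic estimates and the explicit Stokes flow.

\section{The Lagrangian formulation}\label{sec:Lag}
\subsection{The reference domain}
Suppose that $\p\Omega$ is locally the graph of a $B^{3/2}_{2,1}$ function; in particular it is $C^1$. Then $\Omega=X_0(\rO)$ for a smooth bounded domain $\rO$ and an orientation preserving diffeomorphism $X_0\in B^2_{2,1}(\rO)$. Indeed, mollify a $B^{3/2}_{2,1}$ parametrization $\gamma$ of $\p\Omega$ at a small scale $\ve$, and let $\rO$ be bounded by $\gamma_\ve$. The usual extension of $\gamma-\gamma_\ve$ to the $\ve$-neighborhood of $\p\rO$ lies in $B^2_{2,1}$ and has uniformly small gradient. Adding the identity gives $X_0$.

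We identify $\bR^2$ with $\mathbb C$ and put $\nabla^\perp=(-\p_2,\p_1)$. We orient $\Gamma=\p\rO$ with $\rO$ on its left, and write $\p_\Gamma$ for the arc-length derivative.

\subsection{The representation of the geometric quantities}
By an immersion we mean a $C^1$ map $X:\overline\rO\to\bR^2$ whose Jacobian has a positive lower bound. Let $\nabla_X,\Delta_X,\div_X,\Def_X$ be the operators pulled back by $X$, and let $a_X=\det(\nabla X)(\nabla X)^{-1}$. This matrix is linear in $\nabla X$, and the Piola identity reads
\begin{equation}\label{Piola}
\div(a_XU)=\operatorname{tr}(a_X\nabla U)=\det(\nabla X)\div_XU .
\end{equation}
On $\Gamma$ set $\tau_X=\p_\Gamma X/|\p_\Gamma X|$, $n_X=-i\tau_X$, and
\[
\cT_XU=\tau_X\cdot(\Def_XU)n_X,\qquad \cN_XU=n_X\cdot(\Def_XU)n_X,\qquad \mu_X=\p_\Gamma\arg\p_\Gamma X .
\]
Then $\mathrm H\circ X=-\mu_X/|\p_\Gamma X|$. For $0<s\le1$, the curve $X(\Gamma)$ is of class $H^{(3+s)/2}$ exactly when $\mu_X\in H^{(s-1)/2}(\Gamma)$. This is because $H^{(1+s)/2}$ regularity of the tangent angle is invariant under bi-Lipschitz changes of parameter.

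\subsection{The equations in Lagrangian coordinates}
For a triple $y=(U,P,\mu)$ define the linear operator
\begin{equation}\label{L}
\cL_Xy=\begin{pmatrix}U_t-\Delta_XU+\nabla_XP\\ \div(a_XU)\\ \cT_XU\\ P-\cN_XU-\sigma\mu/|\p_\Gamma X|\\ \mu_t-\p_\Gamma\Im(\p_\Gamma U/\p_\Gamma X)\end{pmatrix},
\end{equation}
whose last three components are functions on $\Gamma$. We write $y(0)=(U(0),\mu(0))$. With $(U,P)=(u,p)\circ X$ and $U_0=u_0\circ X_0$, problem \eqref{NS} becomes
\begin{equation}\label{Lag}
\cL_Xy=0,\qquad X=X_0+\int_0^tU\,dt',\qquad y(0)=y_0:=(U_0,\mu_{X_0}).
\end{equation}
The fifth equation just says that $\mu=\mu_X$.

\begin{definition}\label{def:sol}
A solution on $[0,T]$ is a solution of \eqref{Lag} for which each $X(t)$ is an immersion and
\[
U\in W^{1,1}(0,T;B^0_{2,1}(\rO))\cap L^1(0,T;B^2_{2,1}(\rO)),\qquad P\in L^1(0,T;B^1_{2,1}(\rO)).
\]
\end{definition}

The fourth equation then gives $\sigma\mu\in L^1(0,T;B^{1/2}_{2,1}(\Gamma))$. As long as $X(t)$ is injective, we recover a solution of \eqref{NS}.

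An immersion \emph{overlaps} if it takes the same value at two distinct interior points. By degree theory, this property survives small locally uniform perturbations. If $X_0$ is injective on $\overline\rO$ and $X(T)$ overlaps, there is a first time $t_*\in(0,T)$ at which injectivity on $\overline\rO$ fails. Since overlapping is an open condition, the points that meet at $t_*$ lie on $\Gamma$. We say that the solution \emph{splashes} at $t_*$.

\section{Notation and preliminary results}\label{sec:pre}
\subsection{Frames}
Let $\bH=\{\zeta=x_1+ix_2:x_1>0\}$. Let $S^m$ be the space of smooth functions on $\overline\bH$ with $|\nabla^jf|\le C_j(1+|x|)^{m-j}$ for all $j$. Let $r$ be the signed distance to $\Gamma$, positive in $\rO$. We linearize at a smooth immersion $Z$ of $\rO$, called a \emph{frame}, in two settings.

\emph{Uniform frames.} Here $\rO$ is bounded or equal to $\bH$, and $r$ is smooth on $\{|r|<2\}$. The derivatives of orders $1$ to $20$ of $r$ on that set, and of $Z$ on $\rO$, are bounded by $\Lambda$. Also $\det\nabla Z\ge1/\Lambda$ and $0\le\sigma\le1$. We write $B^m=B^m_{2,1}$ and $\iota=1$. Constants depend only on $\Lambda$, and not on the size of $\rO$.

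\emph{Conformal frames.} Here $\rO=\bH$, the function $Z(\zeta)-\zeta$ is rational and belongs to $S^{-1}$, and $Z'\ne0$ on $\overline\bH$. We take $\sigma=0$, and omit $\mu$ and the fifth component of \eqref{L}. We put $\iota=0$ and use the homogeneous spaces $B^m=\dot B^m_{2,1}(\bH)$, with $\|f\|_{B^m}=\|\nabla^mf\|_{B^0}$ for $m=1,2$. Elements of $B^1$ vanish at infinity, and $f\in B^2$ means $\nabla f\in B^1$. Constants are uniform over compact families of frames. We add a dot when the two settings could be confused.

We use the following standard facts \cite{BCD,Tr}. In both settings
\[
B^0=(H^{-1/4},H^{1/4})_{1/2,1}\subset L^2,\qquad B^1\subset L^\infty,\qquad \|f\|_{B^1}^2\le C\|f\|_{B^0}\|f\|_{B^2}.
\]
Here $H^{1/4}$ carries the Gagliardo norm (homogeneous if $\iota=0$) and $H^{-1/4}$ is its dual. We give $B^0$ this interpolation norm. Extension by zero is bounded on $B^0$, a higher order reflection is bounded on $B^0,B^1,B^2$, and the trace maps $B^1$ onto the algebra $B^{1/2}(\Gamma)$.

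\subsection{Products and compositions}
A \emph{reparametrization} is a bi-Lipschitz map $Y$ of $\bH$ onto itself with $\nabla Y-I\in\dot B^1$. We write $f_{(L)}(x)=L^{-1}f(x/L)$.

\begin{lemma}\label{lem:prod}
\begin{enumerate}
\item $\|af\|_{B^m}\le C\|a\|_{B^1}\|f\|_{B^m}$ for $m=0,1$.
\item Let $F$ be smooth with bounded derivatives, and independent of $x$ if $\iota=0$. Then $b\mapsto F(x,\nabla Z+b)-F(x,\nabla Z)$ maps $B^1$ to itself and is Lipschitz on bounded sets.
\item Reparametrizations form a group, and composition with one of them is bounded on $\dot B^0,\dot B^1,\dot B^2$. If $\theta=\|\nabla Y-I\|_{\dot B^1}$ is small, then $\|f\circ Y^{-1}\|_{\dot B^2}\le(1+C\theta)\|f\|_{\dot B^2}$.
\item For fixed $f\in\dot B^0$, $a\in\dot B^1$ and $Y$, both $af_{(L)}$ and $f_{(L)}\circ Y-f_{(L)}$ tend to $0$ in $\dot B^0$ as $L\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
The planar paraproduct estimate gives
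\[
\|af\|_{H^{1/4}}\le C(\|a\|_{L^\infty}+\|\nabla a\|_{L^2})\|f\|_{H^{1/4}}.
\]
By duality and interpolation, the same bound holds in $B^0$. The Leibniz and chain rules now give (1) and (2).

Composition with $Y^{-1}$ is bounded on $\dot H^{1/4}$ by a change of variables. So is its adjoint $g\mapsto(g\circ Y)\det\nabla Y$. For small $\theta$ both norms are at most $1+C\theta$, and interpolation gives the same bound on $\dot B^0$. Using $\nabla(f\circ Y^{-1})=(\nabla f(\nabla Y)^{-1})\circ Y^{-1}$ twice proves (3).

In (4) the operators are uniformly bounded, so we may take $f\in C_c^\infty(\bH)$ and $a\in C_c^\infty(\overline\bH)$. Then $\|af_{(L)}\|_{\dot B^0}\le C\|a\|_{\dot B^0}\|f_{(L)}\|_{\dot B^1}\to0$. The maps $Y_L=L^{-1}Y(L\cdot)$ are uniformly bi-Lipschitz and tend to $\id$ locally uniformly. Thus $f\circ Y_L\to f$ in $L^{3/2}\cap H^{1/2}\subset\dot B^0$, and scale invariance finishes the proof.
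\end{proof}

The proof of (3) also applies to $B^2_{2,1}$ diffeomorphisms of bounded domains. Hence $u_0\in B^0_{2,1}(\Omega)$ implies $U_0\in B^0_{2,1}(\rO)$, and Definition \ref{def:sol} does not depend on the choice of $X_0$.

\subsection{Elliptic regularity}
Let $\bP$ be the orthogonal projection of $L^2(\rO,\det\nabla Z\,dx)$ onto $\mathcal H=\{v:\div_Zv=0\}$. The Stokes operator $\cA$ is the nonnegative self-adjoint operator on $\mathcal H$ with form $\frac12\int|\Def_Zv|^2\det\nabla Z\,dx$ and form domain $\mathcal H\cap H^1$. Let $\Pi_j$ be the spectral projection of $\cA+\iota$ on $[4^j,4^{j+1})$. We write $Q$ for $I-\bP$ in the case $Z=\id$, so that $\div QR=\div R$. The following theorem is proved in Appendix \ref{app:ell}.

\begin{theorem}\label{thm:ell}
In every frame the following statements hold.
\begin{enumerate}
\item $\bP$ is bounded on $B^0$ and $B^1$, and $\|QR\|_{B^2}\le C(\|\div R\|_{B^1}+\iota\|R\|_{L^2})$.
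\item For $v\in\mathcal H$,
\[
\|(\cA+\iota)^{1/2}v\|_{L^2}\simeq\|\nabla v\|_{L^2}+\iota\|v\|_{L^2},\qquad \|v\|_{B^0}\simeq\sum_j\|\Pi_jv\|_{L^2}.
\]
\item If $v\in D(\cA)$ and $\cA v\in B^0$, there is $p$ such that $-\Delta_Zv+\nabla_Zp=\cA v$, $\cT_Zv=0$, $p|_\Gamma=\cN_Zv$, and
\[
\|v\|_{B^2}+\|\nabla p\|_{B^0}\le C\|(\cA+\iota)v\|_{B^0}.
\]
\end{enumerate}
\end{theorem}

\subsection{The lifting of the constraints}
The coefficients of the boundary operators in \eqref{L} are traces of functions $F(x,\nabla X)$ as in Lemma \ref{lem:prod}. We call $F(x,\nabla Z)$ a \emph{fixed coefficient}.

\begin{lemma}\label{lem:Psi}
For $i=1,2$ there is a bilinear map $\Psi=\Psi(a,U)$ with $\Psi=0$, $\nabla\Psi=0$ and $\Delta\Psi=a\,\p_iU$ on $\Gamma$, such that
\[
\|\nabla\Psi\|_{B^m}\le C\|a\|_{B^1}\|U\|_{B^m}\quad(m=0,1,2),\qquad \|\nabla\Psi\|_{B^0}\le C\|a\|_{B^0}\|U\|_{B^1}.
\]
If $a$ is a fixed coefficient, there is such a $\Psi$, linear in $U$, with $\|\nabla\Psi\|_{B^m}\le C\|U\|_{B^m}$.
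\end{lemma}
\begin{proof}
Extend $a$ and $U$ to $\bR^2$, and let $a_j,U_k$ be their Littlewood-Paley pieces. Take $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and set
\[
\Psi=\sum_{j,k}\Psi_{jk},\qquad \Psi_{jk}=\tfrac12r^2\chi(2^lr)\,a_j\,\p_iU_k,\qquad l=\max(j,k).
\]
Bernstein's inequality gives $\|\nabla^n\Psi_{jk}\|_{L^2}\le C2^{(n-3)l+j+2k}\|a_j\|_{L^2}\|U_k\|_{L^2}$ for $0\le n\le4$. By interpolation,
\[
\|\nabla\Psi_{jk}\|_{B^m}\le C2^{(m-2)l+j+2k}\|a_j\|_{L^2}\|U_k\|_{L^2}.
\]
The exponent is at most $j+mk$ for $m\le2$, and at most $k$ for $m=0$. Summing proves the estimates, and the boundary identities follow term by term.

For $a=1$ use $\sum_k\frac12r^2\chi(2^kr)\p_iU_k$. In a uniform frame this sum is bounded in $B^{m+1}$, and we multiply it by the fixed coefficient. In a conformal frame a fixed coefficient is a constant plus an element of $B^1$.
\end{proof}

\begin{lemma}\label{lem:lift}
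There is a linear operator $\cR$, bounded from $B^m\times B^m$ to $B^m$ for $m=0,1,2$, such that $V=\cR(W,W')$ satisfies $\div(a_ZV)=\div W$ in $\rO$ and $\cT_ZV=\div W'$ on $\Gamma$.
\end{lemma}
\begin{proof}
Multiplication by $a_Z^{-1}$ is bounded on $B^0$ and $B^1$, and also on $B^2$ in a uniform frame. In a conformal frame $a_Z^{-1}-I\in S^{-2}\subset B^0\cap B^1$. Estimating $(\nabla a_Z^{-1})w$ in $H^2\subset B^1$ then gives
\[
\|a_Z^{-1}w\|_{B^2}\le C(\|w\|_{B^2}+|w(0)|).
\]
Put $V_1=c+a_Z^{-1}(W-c)$, where $c=0$ in a uniform frame and $c$ is the mean of $W$ on the unit half-disc in a conformal frame. This map is bounded on each $B^m$, and $\div(a_ZV_1)=\div W$ by \eqref{Piola}.

If $\Psi$ and $\nabla\Psi$ vanish on $\Gamma$, then $V_2=\nabla_Z^\perp\Psi=a_Z^{-1}\nabla^\perp\Psi$ satisfies $\div_ZV_2=0$ and $\cT_ZV_2=|\nabla_Zr|^2\Delta\Psi$. By Lemma \ref{lem:Psi} we can arrange $\Delta\Psi=|\nabla_Zr|^{-2}(\div W'-\cT_ZV_1)$ on $\Gamma$. Take $V=V_1+V_2$.
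\end{proof}

\subsection{The energy spaces}
On an interval $(0,T)$, for $U\in C([0,T];B^0)$ and $\mu\in C([0,T];B^{-1/2})$, set
\begin{align*}
\|U\|_{\cE}&=\|U_t\|_{L^1B^0}+\|U\|_{L^2B^1}+\|U\|_{L^1B^2},\\
\|y\|_T&=\|U\|_\cE+\|\nabla P\|_{L^1B^0}+\|\mu_t\|_{L^1B^{-1/2}}+\sigma\|\mu\|_{L^1B^{1/2}}.
\end{align*}
The additive constant in $P$ is determined by the fourth component of \eqref{L}. Initial data are measured by $|y_0|_T=\inf\{\|y\|_T:y(0)=y_0\}$. Using the heat and Poisson semigroups, or functions constant in time, we find
\begin{equation}\label{trace}
\begin{aligned}
|y_0|_T&\le C(\|U_0\|_{B^0}+\|\mu_0\|_{B^{-1/2}}),\\
|y_0|_T&\le \sqrt T\|U_0\|_{B^1}+T\|U_0\|_{B^2}+T\|\mu_0\|_{B^{1/2}},
\end{aligned}
\end{equation}
where $T\le1$ in a uniform frame. By density, $|y_0|_T\to0$ as $T\to0$. In a conformal frame, for the same reason,
\begin{equation}\label{slow}
|f_{(L)}|_T\to0\quad\text{as }L\to\infty\qquad(f\in B^0,\ T<\infty).
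\end{equation}

The right-hand sides have the form $\mathsf F=(f,\div W,\div W'|_\Gamma,K|_\Gamma,g)$. Let $\|\mathsf F\|_\cY$ be the infimum, over all such representations, of
\[
\|f\|_{L^1B^0}+\|W\|_\cE+\|W'\|_\cE+\|\nabla K\|_{L^1B^0}+\|g\|_{L^1B^{-1/2}}.
\]
For coefficients we use $[a]=\|a\|_{L^\infty B^1}+\|a_t\|_{L^2B^0}$. Note that $[\nabla\int_0^tU]\le C\|U\|_\cE$.

\begin{lemma}\label{lem:coef}
Suppose that $[\nabla X-\nabla Z]$, $[\nabla\bar X-\nabla Z]$ and the reciprocals of the Jacobians of $X,\bar X$ are bounded by $M$. Then
\[
\|\cL_Xy\|_\cY\le C_M\|y\|_T,\qquad \|(\cL_X-\cL_{\bar X})y\|_\cY\le C_M[\nabla X-\nabla\bar X]\,\|y\|_T.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:prod}, every difference $a$ of corresponding coefficients satisfies $[a]\le C_M[\nabla X-\nabla\bar X]$. The first, fourth and fifth components are then handled by the product and trace estimates.

For the second component take $W=Q(aU)$ with $a=a_X-a_{\bar X}$. For the third, take for $W'$ a sum of terms $\nabla\Psi(a,U)$. By \eqref{Piola}, Theorem \ref{thm:ell}(1) and Lemma \ref{lem:Psi}, both fields are bounded in $B^m$ by $C\|a\|_{B^1}\|U\|_{B^m}$ for $m=1,2$. Their time derivatives are bounded in $B^0$ by
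\[
C(\|a\|_{B^1}\|U_t\|_{B^0}+\|a_t\|_{B^0}\|U\|_{B^1}).
\]
Integration in time proves the second estimate. The same argument with fixed coefficients bounds $\cL_Z$, and the first estimate follows.
\end{proof}

\section{Main Theorems}\label{sec:main}

\begin{theorem}\label{thm:WP}
Let $\sigma\ge0$, let $\Omega\subset\bR^2$ be a bounded domain with boundary of class $B^{3/2}_{2,1}$, and let $u_0\in B^0_{2,1}(\Omega)$ be divergence-free.
\begin{enumerate}
\item For some $T>0$ there is a unique solution in the sense of Definition \ref{def:sol}. If the solution exists on $[0,T]$, then so do the solutions with nearby data $(X_0,U_0)\in B^2_{2,1}\times B^0_{2,1}$ satisfying $\div_{X_0}U_0=0$. They depend on the data in a Lipschitz manner.
\item Let $\sigma>0$ and $0<s\le1$. If $u_0\in H^s(\Omega)$ and $\p\Omega$ is of class $H^{(3+s)/2}$, then on every such interval
\[
(U,\mu)\in C\big([0,T];H^s(\rO)\times H^{(s-1)/2}(\Gamma)\big).
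\]
If data converge as in (1) and also in these Sobolev norms, the solutions converge in this space. For $s=1$ we have in addition
\[
U\in L^2H^2,\qquad U_t\in L^2L^2,\qquad P\in L^2H^1,\qquad \mu\in L^2H^{1/2}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:IP}
Let $\sigma\ge0$, let $\Omega$ be a smooth bounded domain, and let $u_*\in C^\infty(\overline\Omega)$ be divergence-free. For every $q>1$ and $\ve>0$ there is a divergence-free $u_0\in C^\infty(\overline\Omega)$, satisfying \eqref{compat} and
\[
\|u_0-u_*\|_{B^0_{2,q}(\Omega)}<\ve,
\]
whose solution splashes before time $\ve$. In particular this holds for $B^0_{2,2}=L^2$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:WP}(1) covers all data in $H^s\times H^{s'}$ with $s>0$ and $s'>3/2$. The case $s=1$ of (2) gives the regularity of \cite{CLS} in Lagrangian coordinates, without the smallness assumption. Theorem \ref{thm:IP} shows that neither the condition $s>0$ nor the summation index $1$ for the velocity can be relaxed, even near a disc at rest.
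\end{remark}

\begin{remark}
Theorem \ref{thm:IP} excludes a time of existence for \eqref{NS} that is locally uniform in $L^2$. It does not exhibit a single $L^2$ datum for which no solution of any kind exists. We also leave open the case of a regular velocity and a boundary that is only $H^{3/2}$.
\end{remark}

\section{The construction of solutions}\label{sec:con}
In this section the frame is either conformal, or uniform with $\rO$ bounded.

\subsection{The linearized problem}
\begin{proposition}\label{prop:lin}
There are $T_0>0$ and $C_0\ge1$, with $T_0=\infty$ in a conformal frame, such that the following holds for $T\le T_0$. If the second component of $\mathsf F$ equals $\div(a_ZU_0)$ at $t=0$, then the problem $\cL_Zy=\mathsf F$, $y(0)=y_0$ has a unique solution, and
\[
\|y\|_T\le C_0(|y_0|_T+\|\mathsf F\|_\cY).
\]
\end{proposition}
\begin{proof}
We take $T\le1$ in a uniform frame.

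\noindent{\bf Step 1: The Stokes semigroup.}
Suppose that $V_t+\cA V=\bP f$ and $V(0)=0$. The spectral theorem gives $4^j\|\Pi_jV\|_{L^1L^2}\le C\|\Pi_j\bP f\|_{L^1L^2}$. Summing and using Theorem \ref{thm:ell}, we obtain for $V$ and its pressure
\begin{equation}\label{MR}
\|V\|_\cE+\|\nabla p\|_{L^1B^0}\le C\|f\|_{L^1B^0}.
\end{equation}
Here $(I-\bP)f$, which is the gradient of a function vanishing on $\Gamma$, is included in $\nabla_Zp$. Similarly, for $v\in\mathcal H$,
\begin{equation}\label{free}
\begin{aligned}
\|(\cA+\iota)e^{-t\cA}v\|_{L^1B^0}&\le C\sum_j\min(1,4^jT)\|\Pi_jv\|_{L^2}\\
&\le C\min\big(\|v\|_{B^0},\sqrt T\|v\|_{B^1}\big).
\end{aligned}
\end{equation}

\noindent{\bf Step 2: Reduction of the data.}
Subtract an almost optimal extension of $y_0$. By Lemma \ref{lem:coef} we may then assume $y_0=0$, so that $\div W(0)=0$. The field $V_1=\cR(W,W')$ has $V_1(0)\in\mathcal H$. For finite $T$, choose $t_1$ with $\sqrt T\|V_1(t_1)\|_{B^1}\le\|V_1\|_\cE$ and write
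\[
V_1(0)=\bP V_1(t_1)-\bP\int_0^{t_1}\p_tV_1\,dt.
\]
By \eqref{free}, the field $V_2=V_1-e^{-t\cA}V_1(0)$ satisfies $\|\p_tV_2\|_{L^1B^0}+\|V_2\|_{L^1B^2}\le C\|V_1\|_\cE$. Since $V_2(0)=0$, interpolation bounds its $L^2B^1$ norm as well. The constants do not depend on $T$, so $T=\infty$ is included. Subtracting $(V_2,K,0)$ reduces us to $\mathsf F=(f,0,0,0,g)$ and $y_0=0$. In a conformal frame, \eqref{MR} completes the proof.

\noindent{\bf Step 3: Surface tension.}
We subtract an approximation of the Stokes flow driven by the curvature. This is analogous to the effective velocity used for compressible fluids \cite{Ha}.

Let $(\ell,\varrho)$ be arc-length and inward distance for the immersed curve $Z(\Gamma)$. They are coordinates on a collar of $\Gamma$ of width $c(\Lambda)$, where the metric is $d\varrho^2+(1-\kappa\varrho)^2d\ell^2$. Let $\chi(\varrho)$ be a cut-off to the collar. On each boundary component let $|D|=|\p_\ell|$, and let $\Pi$ project on the frequencies of size at least $1$. For $\nu=\mu/|\p_\Gamma Z|$ define
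\[
\psi_0=\tfrac12|D|^{-1}\p_\ell^{-1}\Pi\nu,\qquad \psi=\chi\,(1+\varrho|D|)e^{-\varrho|D|}\psi_0,\qquad \cW\nu=\nabla_Z^\perp\psi.
\]
By Plancherel's theorem and interpolation, $\cW$ maps $B^{m-3/2}(\Gamma)$ to $B^m$ for $m=0,1,2$. On $\Gamma$ we have $\psi_\varrho=0$ and $\psi_{\varrho\varrho}=\psi_{\ell\ell}$. Consequently
\[
\cW\nu=-(\p_\ell\psi_0)n_Z,\qquad \cT_Z\cW\nu=0,\qquad \cN_Z\cW\nu=2\kappa\,\p_\ell\psi_0 .
\]
Let $q_\nu$ be the sum of $\chi e^{-\varrho|D|}\nu$ and a bounded linear extension of $2\kappa\p_\ell\psi_0$ from $B^{1/2}(\Gamma)$ to $B^1$. Then $q_\nu-\cN_Z\cW\nu=\nu$ on $\Gamma$. Moreover,
\[
E\nu:=-\Delta_Z\cW\nu+\nabla_Zq_\nu\quad\text{satisfies}\quad\|E\nu\|_{B^0}\le C\|\nu\|_{B^{-1/2}}.
\]
Indeed, if $\kappa=0$ and $\chi=1$, then $(\cW\nu,e^{-\varrho|D|}\Pi\nu)$ solves the Stokes system exactly. Each remaining term has one derivative fewer, or has a factor $\varrho$, which gains one derivative on Poisson extensions.

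Put $U=V+\sigma\cW\nu$ and $P=p+\sigma q_\nu$. The problem is equivalent to
\begin{align*}
V_t+\cA V&=\bP(f-\sigma\cW\nu_t-\sigma E\nu),\\
\nu_t+\tfrac\sigma2|D|\Pi\nu&=g/|\p_\Gamma Z|-\p_\ell(n_Z\cdot\p_\ell V),
\end{align*}
with zero initial values. Given $V$, solve the second equation on each dyadic block. This gives
\begin{align*}
\|\nu_t\|_{L^1B^{-1/2}}+\sigma\|\nu\|_{L^1B^{1/2}}&\le C(\|g\|_{L^1B^{-1/2}}+\|V\|_{L^1B^2}),\\
\|\nu_t\|_{L^1B^{-3/2}}+\sigma\|\nu\|_{L^1B^{-1/2}}&\le C(\|g\|_{L^1B^{-1/2}}+\sqrt T\|V\|_{L^2B^1}).
\end{align*}
By the second bound and \eqref{MR}, the equation for $V$ defines a contraction if $T\le T_0(\Lambda)$. The first bound then completes the estimate of $\|y\|_T$.
\end{proof}

\subsection{The nonlinear problem}
\begin{proposition}\label{prop:nl}
There is $\delta_*>0$ such that the following holds for $T\le T_0$.
\begin{enumerate}
\item If $\div_{X_0}U_0=0$, $\|\nabla X_0-\nabla Z\|_{B^1}\le\delta_*$ and $|y_0|_T\le\delta_*$, then \eqref{Lag} has a solution with $\|y\|_T\le2C_0|y_0|_T$.
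\item Let $y,\bar y$ be any triples of norm at most $2C_0\delta_*$. Let $X=X_0+\int_0^tU$ and $\bar X=\bar X_0+\int_0^t\bar U$, where $\nabla X_0$ and $\nabla\bar X_0$ are within $\delta_*$ of $\nabla Z$ in $B^1$. Then
\begin{equation}\label{stab}
\|y-\bar y\|_T\le C\big(|y(0)-\bar y(0)|_T+\|\nabla X_0-\nabla\bar X_0\|_{B^1}+\|\cL_Xy-\cL_{\bar X}\bar y\|_\cY\big).
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\mathsf N(y)=(\cL_Z-\cL_X)y$. Under the assumptions of (2), Lemma \ref{lem:coef} gives
\begin{equation}\label{N}
\begin{aligned}
\|\mathsf N(y)\|_\cY&\le C(\|\nabla X_0-\nabla Z\|_{B^1}+\|y\|_T)\|y\|_T,\\
\|\mathsf N(y)-\mathsf N(\bar y)\|_\cY&\le C(\|\nabla X_0-\nabla Z\|_{B^1}+\|y\|_T+\|\bar y\|_T)\|y-\bar y\|_T\\
&\quad+C\|\nabla X_0-\nabla\bar X_0\|_{B^1}\|\bar y\|_T .
\end{aligned}
\end{equation}
Consider the complete set of triples with $y(0)=y_0$ and $\|y\|_T\le2C_0\delta_*$, pressures being taken modulo functions of time. Send $y$ to the solution $y'$ of $\cL_Zy'=\mathsf N(y)$, $y'(0)=y_0$. The hypothesis of Proposition \ref{prop:lin} holds because $\div(a_{X_0}U_0)=0$. For small $\delta_*$ this map is a contraction, and the first bound in \eqref{N} gives the estimate in (1).

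For (2), apply Proposition \ref{prop:lin} to $\cL_Z(y-\bar y)=\cL_Xy-\cL_{\bar X}\bar y+\mathsf N(y)-\mathsf N(\bar y)$, and absorb the small term.
\end{proof}

\subsection{Large data and the continuation argument}\label{sec:dilate}
\begin{proof}[Proof of Theorem \ref{thm:WP}(1)]
Let $X$ range over a compact set of immersions in $B^2(\rO)$, extended to $\bR^2$. Put $X^\rho=\rho^{-1}X(\rho\,\cdot)$ and $Z=\mathsf SX^\rho$, where $\mathsf S$ is a smooth Fourier cut-off at frequency $1$. With $\Delta_j$ denoting the Littlewood-Paley projections,
\begin{equation}\label{tail}
\|\nabla X^\rho-\nabla Z\|_{B^1}\le C\sum_{2^j\ge c/\rho}2^j\|\Delta_j\nabla X\|_{L^2}\to0\qquad(\rho\to0)
\end{equation}
uniformly in $X$. Each derivative of $Z$ is bounded by a multiple of $\|\nabla X\|_{L^\infty}$. Hence, for small $\rho$, $Z$ is a uniform frame on $\rO/\rho$ whose constant $\Lambda$ is independent of $\rho$ and $X$. Fix $\rho$ so that $\rho\sigma\le1$ and the left side of \eqref{tail} is less than $\delta_*/2$.

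Apply this to $X_0$. Since $|y_0|_T\to0$ as $T\to0$, Proposition \ref{prop:nl}(1) and \eqref{scaling} give existence. Next apply it to $\{X(t):0\le t\le T\}$ for a given solution, and divide $[0,T]$ into finitely many short intervals on which the norm of $y$ is less than $\delta_*/2$. Proposition \ref{prop:nl}, used on each in turn, gives existence for nearby data and Lipschitz dependence in the norm $\|\cdot\|_T$. Finally, every solution has small norm on short intervals, so \eqref{stab} gives uniqueness.
\end{proof}

\section{The estimates in Sobolev spaces}\label{sec:Sob}
We prove Theorem \ref{thm:WP}(2). After the dilation of Section \ref{sec:dilate}, set
\[
\phi(t)=\|U_t\|_{B^0}+\|U\|_{B^2}+\|\nabla P\|_{B^0}+\|\mu_t\|_{B^{-1/2}}+\|\mu\|_{B^{1/2}},\qquad \omega(h)=\int_0^h\phi\,dt.
\]
Constants may now depend on $\sigma>0$ and on the solution.

\subsection{The estimate near $t=0$}
We claim that, for small $h_0$,
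\begin{equation}\label{omega}
\int_0^{h_0}h^{-s}\omega(h)^2\,\frac{dh}h<\infty.
\end{equation}
Apply $\cR$ to the fields $W,W'$ constructed in the proof of Lemma \ref{lem:coef} for $\cL_{X_0}-\cL_Z$, and add the identity. We obtain a linear operator $M$ with
\[
\div(a_ZMU)=\div(a_{X_0}U),\qquad \cT_ZMU=\cT_{X_0}U,\qquad \|M-I\|_{B^m\to B^m}\le C\delta_*
\]
for $m=0,1,2$. For small $\delta_*$ it is invertible on these spaces and, by interpolation, on $H^s$. Thus $v=MU_0\in\mathcal H\cap H^s$. Since $\bP$ maps $L^2$ to $\mathcal H$ and $H^1$ to $D(\cA^{1/2})$ (Appendix \ref{app:ell}), interpolation shows that $v\in D(\cA^{s/2})$.

Let $U^\flat=M^{-1}\sum_{4^j\le1/h}\Pi_jv$, and let $\mu^\flat$ be the part of $\mu_0$ with frequencies below $1/h$. Define
\[
k(h)=\|U_0-U^\flat\|_{B^0}+h\|U^\flat\|_{B^2}+\|\mu_0-\mu^\flat\|_{B^{-1/2}}+h\|\mu^\flat\|_{B^{1/2}}.
\]
By Theorem \ref{thm:ell},
\[
k(h)\le C\sum_j\Big(\min(1,4^jh)\|\Pi_jv\|_{L^2}+\min(1,2^jh)2^{-j/2}\|\Delta_j\mu_0\|_{L^2}\Big).
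\]
Young's inequality for sequences shows that $k$ satisfies \eqref{omega}.

The time-independent triple $y^\flat=(U^\flat,0,\mu^\flat)$ annihilates the second and third components of $\cL_{X_0}$. Hence $\|\cL_{X_0}y^\flat\|_\cY\le Ck(h)$ on $(0,h)$. On the same interval,
\[
\|\cL_{X_0}y\|_\cY=\|(\cL_{X_0}-\cL_X)y\|_\cY\le C|y_0|_h^2\le Ch^{2s/3}.
\]
The last bound follows from \eqref{trace}, after splitting $U_0$ at frequency $h^{-1/2}$ and $\mu_0$ at frequency $h^{-1}$. By Lemma \ref{lem:coef}, the estimate of Proposition \ref{prop:lin} also holds for $\cL_{X_0}$. Applied to $y-y^\flat$, it gives $\omega(h)\le C(k(h)+h^{2s/3})$. This proves \eqref{omega}.

\subsection{The propagation of regularity}
The translate $y(\cdot+h)$ is a solution whose data are within $C\omega(h)$ of those of $y$. Lipschitz dependence therefore gives
\begin{equation}\label{translate}
\int_0^T|\phi(t+h)-\phi(t)|\,dt\le C\omega(h),\qquad\text{and hence}\qquad \sup_{t\le T}\int_t^{t+h}\phi\le C\omega(h).
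\end{equation}
Compare $(U,\mu)(t)$ with its mean over $(t,t+h)$. We see that its $K$-functional at $h$, for the couple $(B^0\times B^{-1/2},B^2\times B^{1/2})$, is at most $C\omega(h)$. The real interpolation space of indices $(s/2,2)$ for this couple is $H^s\times H^{(s-1)/2}$. Thus \eqref{omega} and dominated convergence give continuity in time with values in that space.

For a convergent sequence of data, the fields $v$ converge in $H^s$. The integrals \eqref{omega} then tend to zero uniformly as $h_0\to0$. Together with (1), this proves continuous dependence.

If $s=1$, then \eqref{omega} and \eqref{translate} give
\[
\phi\in B^{1/2}_{1,2}(0,T)=(L^1,W^{1,1})_{1/2,2}\subset(L^1,L^\infty)_{1/2,2}=L^2(0,T).
\]
The fourth equation controls the trace of $P$, and the remaining assertions follow. \qed

\section{The construction of a splash from small data}\label{sec:splash}
We first work on $\bH$ with $\sigma=0$, $X_0=\id$ and homogeneous spaces. Call a solution \emph{admissible} if $\|y\|_\infty<\infty$ and if, for every $t\ge0$, there are a conformal frame $Z$ and a reparametrization $Y$ with
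\[
\|X(t)\circ Y^{-1}-Z\|_{B^2}<\delta_*(Z).
\]
For such a solution $U(t)\to0$ in $B^0$, and $X(t)-\id$ converges in $B^2$ as $t\to\infty$. This defines $X(\infty)$ up to a translation. The equations are invariant under reparametrization.

\begin{proposition}\label{prop:half}
For every $q\in(1,2]$ and $\ve>0$ there is an admissible solution such that $X(T)$ overlaps for some $T<\infty$, and whose initial velocity $v_0\in B^0$, extended by zero, satisfies $\|v_0\|_{\dot B^0_{2,q}(\bR^2)}<\ve$.
\end{proposition}

\subsection{A key family of Stokes flows}
The next lemma is proved in Appendix \ref{app:fam}.

\begin{lemma}\label{lem:fam}
For every small $\ve_0>0$ there is a smooth family of conformal frames $Z_k$, $k_0\le k\le k_1$, with the following properties.
\begin{enumerate}
\item $Z_{k_0}-\id=O(\ve_0)$ in $S^{-1}$, and $Z_{k_1}$ overlaps.
\item In the frame $Z_k$ there is a solution $(v_k,p_k)$ of the stationary Stokes system, with no force and no traction, and a real number $\alpha_k$, such that
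\begin{gather*}
v_k-\alpha_k(-x_1,x_2)\in S^{-1},\qquad p_k+2\alpha_k\in S^{-2},\\
v_k=\p_kZ_k+\alpha_k\zeta Z_k'\quad\text{on }\p\bH .
\end{gather*}
For fixed $\ve_0$, the numbers $\alpha_k$ and these symbols are bounded uniformly in $k$.
\end{enumerate}
\end{lemma}

We truncate these flows at a large distance $L$.

\begin{lemma}\label{lem:trunc}
There is a divergence-free $w\in B^0$ with the following property. For each $k$ and all large $L$, there are $\eta_L\in D(\cA)$ in the frame $Z_k$, and a field $\beta_L$ tangent to $\p\bH$, such that as $L\to\infty$
\[
\|\cA\eta_L-\alpha_kw_{(L)}\|_{B^0}\to0,\qquad \|\eta_L-\p_kZ_k-Z_k'\beta_L\|_{B^2}\to0 .
\]
The fields $\beta_L$ are bounded in $S^1\cap B^2$, uniformly in $k$ and $L$.
\end{lemma}
\begin{proof}
We drop the subscript $k$. Let $\chi$ be a radial cut-off, equal to $1$ for $|x|\le2$ and supported in $|x|<3$, and let $\chi_L=\chi(\cdot/L)$. Put
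\[
\eta^0=\nabla^\perp(\chi x_1x_2),\qquad f^0=-\Delta\eta^0+2\nabla\p_1\eta^0_1,\qquad w=(I-Q)f^0 .
\]
The stream function of $\eta^0$ is odd in $x_1$. So $\eta^0$ is tangent to $\p\bH$ and $\cT_\id\eta^0=0$.

Write $v=\nabla_Z^\perp\psi$. On $\{x\in\overline\bH:1\le|x|\le4\}$ we have $L^{-2}\psi(Lx)\to\alpha x_1x_2$ and $L^{-1}Z(Lx)\to x$ in $C^\infty$. The tangential stress of $\nabla^\perp_Z(\chi_L\psi)$ is supported in $2L\le|x|\le3L$, and it tends to zero smoothly in the variable $x/L$. As in Lemma \ref{lem:lift}, we can therefore find $e_L\to0$ in $C_c^\infty(\{1<|x|<4\})$ such that
\[
\eta_L=\nabla^\perp_Z\big(\chi_L\psi+x_1^2e_L(x/L)\big)\quad\text{satisfies}\quad\cT_Z\eta_L=0.
\]
Extend $\cN_Z$ to $\bH$ by using $n_Z=-Z'/|Z'|$, and put $\pi_L=\cN_Z\eta_L+\chi_L(p-\cN_Zv)$. The pair $(\eta_L,\pi_L)$ has no traction, so $\cA\eta_L=\bP f_L$ with $f_L=-\Delta_Z\eta_L+\nabla_Z\pi_L$. This force is supported in $L\le|x|\le4L$, and $Lf_L(L\cdot)\to\alpha f^0$ smoothly. The first limit now follows from \eqref{Pconf} and Lemma \ref{lem:prod}(4).

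By Lemma \ref{lem:fam}, $(v-\p_kZ)/Z'=\alpha(-x_1,x_2)+\beta'$, where $\beta'\in S^{-1}$ vanishes on $\p\bH$. Set $\beta_L=\alpha L\eta^0(\cdot/L)+\beta'$, which has the stated bounds. The error $R_L=\eta_L-\p_kZ-Z'\beta_L$ vanishes for $|x|\le L$ and equals a fixed element of $S^{-1}$ for $|x|\ge4L$. In between, $L^{-1}R_L(L\cdot)\to0$ smoothly. Thus the gradient of $L^{-1}R_L(L\cdot)$ tends to zero in $H^2\subset B^1$. The second limit follows by scale invariance.
\end{proof}

We shall use the identity
\begin{equation}\label{displ}
\int_0^\infty e^{-t\cA}\cA\eta\,dt=\eta\quad\text{in }B^2\qquad(\eta\in D(\cA),\ \cA\eta\in B^0),
\end{equation}
which holds because $\|e^{-t\cA}\eta\|_{B^2}\le C\|e^{-t\cA}\cA\eta\|_{B^0}\to0$.

\subsection{The creation of a wrinkle}
The first shape has to be produced exactly, since any error in it would later be amplified.

\begin{lemma}\label{lem:seed}
If $\ve_0$ is small, there are an admissible solution with $\|U_0\|_{B^0}\le C\ve_0$ and a reparametrization $Y_0$ such that $X(\infty)=Z_{k_0}\circ Y_0$ up to a translation. Here $C$ is independent of $\ve_0$.
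\end{lemma}
\begin{proof}
Use Proposition \ref{prop:nl} with $Z=\id$ and $T=\infty$. For small $U_0$, the final displacement is
\[
\xi(U_0)=X(\infty)-\id=\int_0^\infty e^{-t\cA}U_0\,dt+R(U_0),
\]
where all terms are normalized to vanish at the origin. We have $R(0)=0$. By \eqref{N} and Proposition \ref{prop:lin}, $R:B^0\to B^2$ has Lipschitz constant at most $C\theta$ on the ball of radius $\theta$.

Consider functions $h(x_2)$ with $h(0)=0$ and norm $\|h'\|_{\dot B^{1/2}}$. Put $\mathsf Eh=-2\nabla e^{-x_1|D|}|D|h$, where $|D|=|\p_2|$. This is a bounded map into the divergence-free fields in $B^0$. If $h$ is a single dyadic block, the field
\[
\eta=-\nabla^\perp\big((1+x_1|D|)e^{-x_1|D|}\p_2^{-1}h\big)
\]
satisfies $\eta_1=h$ and $\Def\eta\,n=0$ on $\p\bH$, so that $\cA\eta=-\Delta\eta=\mathsf Eh$. By \eqref{displ} and summation,
\[
\xi_1(\mathsf Eh)=h+R_1(\mathsf Eh)\quad\text{on }\p\bH .
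\]

The domain $Z_{k_0}(\bH)-Z_{k_0}(0)$ has the form $\{x_1>\gamma(x_2)\}$, where $\gamma(0)=0$ and $|\gamma^{(m)}(x_2)|\le C_m\ve_0(1+|x_2|)^{-1-m}$ for $m\ge1$. We solve
\begin{equation}\label{seedeq}
h=\gamma\big(x_2+\xi_2(\mathsf Eh)\big)-R_1(\mathsf Eh)\quad\text{on }\p\bH .
\end{equation}
Normalized displacements, and their differences, satisfy $|\xi(x)|\le C|x|\,\|\xi\|_{B^2}$. Hence, for small $\xi$, the map $\xi\mapsto\gamma'(x_2+\xi_2)$ into $H^1(\bR)\subset\dot B^{1/2}$ has size and Lipschitz constant $O(\ve_0)$. Since $\dot B^{1/2}$ is an algebra, the right side of \eqref{seedeq} is a contraction on a ball of radius $C\ve_0$.

Take $U_0=\mathsf Eh$ for the fixed point $h$. The maps $Z_{k_0}(0)+\id+\xi$ and $Z_{k_0}$ have gradients close to $I$, and they are bi-Lipschitz onto the same domain. So the first equals $Z_{k_0}\circ Y_0$, with $Y_0$ bi-Lipschitz and
\[
\nabla Y_0=\big((\nabla Z_{k_0})^{-1}\circ Y_0\big)(I+\nabla\xi).
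\]
This formula first gives $\nabla^2Y_0\in L^2$. It follows that $(\nabla Z_{k_0})^{-1}\circ Y_0-I\in H^2\subset B^1$, and hence $\nabla Y_0-I\in B^1$.
\end{proof}

\subsection{The amplification of the wrinkle}
\begin{proof}[Proof of Proposition \ref{prop:half}]
Fix $\ve_0$ so that the datum in Lemma \ref{lem:seed} has $\dot B^0_{2,q}$ norm less than $\ve/2$. Let $\delta=(k_1-k_0)/N$. From now on constants may depend on $\ve_0$, but not on $N$.

For $j=0,\dots,N$ we construct admissible solutions $(X^j,U^j)$ and reparametrizations $Y_j$, and we estimate
\[
\xi^j=X^j(\infty)\circ Y_j^{-1}-Z_{k_0+j\delta},\qquad e_j=\|\xi^j\|_{B^2}.
\]
Lemma \ref{lem:seed} gives $e_0=0$. Suppose that the $j$-th solution is known and that $e_j\le\delta_*/2$, where $\delta_*$ is valid for all the frames $Z_k$. Put $k=k_0+j\delta$ and take
\begin{equation}\label{add}
U^{j+1}(0)=U^j(0)+\delta\alpha_kw_{(L)},
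\end{equation}
where $L$ is a large power of $2$ chosen below.

\noindent{\bf Step 1: The new eddy does not act in bounded time.}
Fix $T<\infty$. By admissibility, $[0,T]$ is a union of finitely many intervals on each of which the $j$-th solution, after a reparametrization, satisfies the smallness conditions of Proposition \ref{prop:nl} strictly. We apply that proposition on the successive intervals, using \eqref{slow} and Lemma \ref{lem:prod}(4). It shows that the new solution exists on $[0,T]$ for large $L$, and that the norm of the difference of the two solutions tends to zero on each interval. This norm controls $\p_t(U^{j+1}-U^j)$ in $L^1B^0$. So at each endpoint $t$, and finally at $t=T$,
\[
\|U^{j+1}(t)-U^j(t)-\delta\alpha_kw_{(L)}\|_{B^0}+\|X^{j+1}(t)-X^j(t)\|_{B^2}\to0\qquad(L\to\infty).
\]
Write $(X,U)=(X^{j+1},U^{j+1})\circ Y_j^{-1}$. Choose first $T$ and then $L$ large. By Lemma \ref{lem:trunc} we can achieve
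\[
\|X(T)-Z_k-\xi^j\|_{B^2}+\|U(T)-\delta\cA\eta_L\|_{B^0}\le\delta^2,\qquad \|\eta_L-\p_kZ_k-Z_k'\beta_L\|_{B^2}\le\delta .
\]
No bound on $Y_j$ uniform in $j$ is needed, since $Y_j$ is fixed before $T$ and $L$.

\noindent{\bf Step 2: The action of the new eddy.}
Proposition \ref{prop:nl} in the frame $Z_k$ continues the solution to $[T,\infty)$, with norm at most $C\delta$ there. For small $\delta$ the new solution is therefore admissible. By \eqref{N} and Proposition \ref{prop:lin}, on $[T,\infty)$,
\[
\|U-\delta e^{-(t-T)\cA}\cA\eta_L\|_\cE\le C\delta(\delta+e_j).
\]
Integrating and using \eqref{displ}, we obtain in $B^2$
\[
X(\infty)=Z_k+\delta(\p_kZ_k+Z_k'\beta_L)+\xi^j+O\big(\delta(\delta+e_j)\big).
\]
Since $\beta_L$ is tangent to $\p\bH$, the map $\id+\delta\beta_L$ is a reparametrization. The functions $Z_k-\id$ and their $k$-derivatives are bounded in $S^{-1}$, and $\beta_L$ is bounded in $S^1$. Taylor's formula thus gives
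\[
Z_{k+\delta}\circ(\id+\delta\beta_L)=Z_k+\delta(\p_kZ_k+Z_k'\beta_L)+O(\delta^2),
\]
with the error measured in $S^{-1}\subset B^2$. Put $Y_{j+1}=(\id+\delta\beta_L)\circ Y_j$. Lemma \ref{lem:prod}(3) yields
\[
e_{j+1}\le(1+C\delta)e_j+C\delta^2 .
\]

\noindent{\bf Step 3: Conclusion.}
Since $N\delta=k_1-k_0$, we get $e_j\le C\delta$ for all $j\le N$. This closes the induction when $N$ is large. The map $Z_{k_1}$ overlaps and $\|\nabla\xi^N\|_{L^\infty}\le C\delta$. So $X^N(\infty)$ overlaps for large $N$, and then so does $X^N(T)$ for some finite $T$.

As $L\to\infty$, the two terms in \eqref{add} separate in frequency, so
\[
\|U^{j+1}(0)\|^q_{\dot B^0_{2,q}}\to\|U^j(0)\|^q_{\dot B^0_{2,q}}+|\delta\alpha_k|^q\|w\|^q_{\dot B^0_{2,q}}.
\]
If $L$ is taken large enough at each step, $v_0=U^N(0)$ satisfies
\[
\|v_0\|^q_{\dot B^0_{2,q}}\le(\ve/2)^q+CN^{1-q}.
\]
Since $q>1$, this is less than $\ve^q$ for large $N$.
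\end{proof}

\subsection{The passage to a bounded domain with surface tension}
\begin{proof}[Proof of Theorem \ref{thm:IP}]
We may assume $q\le2$. After a rigid motion, $\Omega\subset\bH$ and $0\in\p\Omega$. Let $(X,U,P)$, $v_0$ and $T$ be given by Proposition \ref{prop:half}, and consider the divergence-free field
\[
u_0=u_*+\rho^{-1}v_0(\cdot/\rho)\big|_\Omega .
\]
Then $u_0\in B^0_{2,1}(\Omega)$ and $\|u_0-u_*\|_{B^0_{2,q}}\le C\ve$, uniformly in $\rho$. We show that for all small $\rho$ its solution overlaps at time $\rho^2T$.

\noindent{\bf Step 1: The reference domains.}
Flatten $\p\Omega$ near $0$. This gives a smooth domain $\rO\subset\bH$ which coincides with $\bH$ near $0$, and a diffeomorphism $\Phi:\overline\rO\to\overline\Omega$ with $\Phi(0)=0$ and $\nabla\Phi(0)=I$. After the dilation \eqref{scaling}, the surface tension is $\rho\sigma$ and the reference domain is $\rO_\rho=\rO/\rho$. The data become $\Phi_\rho$ and $U_*^\rho+v_0\circ\Phi_\rho$, where
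\[
\Phi_\rho=\rho^{-1}\Phi(\rho\,\cdot),\qquad U_*^\rho=\rho\,(u_*\circ\Phi)(\rho\,\cdot).
\]
As $\rho\to0$, $\Phi_\rho\to\id$ smoothly on bounded sets. As in Lemma \ref{lem:prod}(4), $\|v_0\circ\Phi_\rho-v_0\|_{B^0(\rO_\rho)}\to0$. The field $U_*^\rho$ is bounded in $L^2$, tends to zero uniformly, and its gradient tends to zero in every $H^m$.

For $t\le T$ put $Z^t=\Phi_\rho+\mathsf S(X(t)-\id)$. The dilation argument of \eqref{tail} applies to the half-plane solution, and dilating that solution by a fixed factor only renames $\rho$. We also have $\det\nabla X=1$, and $\nabla X(t)\to I$ at infinity uniformly in $t$. We may therefore assume that, for small $\rho$, the $Z^t$ are uniform frames on $\rO_\rho$ with a common constant $\Lambda$, and that
\[
\|(I-\mathsf S)(\nabla X(t)-I)\|_{B^1}<\delta_*(\Lambda)/4\qquad(t\le T).
\]

\noindent{\bf Step 2: An approximate solution.}
Since $T<\infty$, $U$ also belongs to the inhomogeneous space $\cE$ on $\bH$. Given $\theta>0$, choose $\tilde U,\tilde P\in C_c^\infty([0,T]\times\overline\bH)$ with
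\[
\|\tilde U-U\|_\cE+\|\tilde U(0)-v_0\|_{B^0}+\|\tilde P-P\|_{L^1\dot B^1}\le\theta,
\]
and put $\tilde X=\id+\int_0^t\tilde U$. Apply Lemma \ref{lem:coef} in the uniform frame $\id$ on $\bH$, with $\sigma=0$, and Lemma \ref{lem:prod} to the fourth component. The first four components of $\cL_{\tilde X}(\tilde U,\tilde P)$ have the form $(f,\div W,\div W'|_{\p\bH},K|_{\p\bH})$, with
\[
\|f\|_{L^1B^0}+\|W\|_\cE+\|W'\|_\cE+\|K\|_{L^1\dot B^1}\le C\theta.
\]
These components are supported in some ball $|x|\le R$, with $R\ge1$. For small $\rho$ we may regard them as data on $\rO_\rho$, and their $\cY$ norm there is still at most $C\theta$, with $C$ independent of $R$. To see this, restrict $f$ and $W$ to $\rO_\rho\subset\bH$, replace $K$ by $\chi_RK$, and apply Lemma \ref{lem:Psi} to $\chi_R\div W'$.

On $\rO_\rho$ define
\[
\bar U=\tilde U+U_*^\rho,\qquad \bar X=\Phi_\rho+\int_0^t\bar U,\qquad \bar y=(\bar U,\tilde P,\mu_{\bar X}).
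\]
Fix $\theta$ and let $\rho\to0$. The fifth component of $\cL_{\bar X}\bar y$ vanishes. The function $\mu_{\bar X}$ is bounded in every $H^m(\p\rO_\rho)$, so the surface tension term, which carries the factor $\rho\sigma$, tends to zero. By Step 1, the first, third and fourth components differ from those above by terms tending to zero in $C^1([0,T];H^m)$ for every $m$, and hence in $\cY$. Since $\div(a_{\Phi_\rho}U_*^\rho)=0$, the second component differs by the divergence of
\[
(a_{\bar X}-a_{\tilde X})\tilde U+(a_{\bar X}-a_{\Phi_\rho})U_*^\rho,
\]
which tends to zero in the same spaces. Therefore
\[
\limsup_{\rho\to0}\|\cL_{\bar X}\bar y\|_\cY\le C\theta.
\]

\noindent{\bf Step 3: Stability.}
The norm $\|U\|_\cE$ is small on short intervals, $U_*^\rho$ is bounded in $B^2$, and $\|\p_t\mu_{\bar X}\|_{B^{-1/2}}\le C\|\bar U\|_{B^2}$. So there is a partition of $[0,T]$, independent of $\theta$ and $\rho$, into intervals of length at most $T_0$ with the following property. If $\theta$ and then $\rho$ are small, the norm of $\bar y$ on each interval is less than $\delta_*/2$, and $\|\nabla\bar X(t)-\nabla Z^t\|_{B^1}<\delta_*/2$ at its left endpoint $t$.

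Apply Proposition \ref{prop:nl} on these intervals in turn. The exact solution $X^\rho$ exists on $[0,T]$, and
\[
\|\nabla X^\rho(T)-\nabla\bar X(T)\|_{L^\infty}\le C\theta+o(1).
\]
Since $\theta$ is arbitrary, $\nabla X^\rho(T)\to\nabla X(T)$ locally uniformly. Thus $X^\rho(T)$ overlaps for small $\rho$. We choose $\rho$ so that also $\rho^2T<\ve$.

Finally, let $\cA$ be the Stokes operator of $\Omega$. The fields $e^{-t\cA}u_0$ are smooth, satisfy \eqref{compat}, and tend to $u_0$ in $B^0_{2,1}$ as $t\to0$. By Theorem \ref{thm:WP}(1), their solutions also overlap at time $\rho^2T$ when $t$ is small. They therefore splash before that time.
\end{proof}

\appendix
\section{Proof of Theorem \ref{thm:ell}}\label{app:ell}

\noindent{\bf Part 1: The projection and Korn's inequality.}
We have $(I-\bP)R=\nabla_Z\varphi$, where $\Delta_Z\varphi=\div_ZR$ and $\varphi|_\Gamma=0$. In a uniform frame, sum the local regularity estimates for this Dirichlet problem over patches of size $c(\Lambda)$. This gives
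\[
\|\nabla\varphi\|_{H^{m+1}}\le C(\|\div_ZR\|_{H^m}+\|R\|_{L^2}),\qquad m=0,1,2.
\]
Hence $\bP$ is bounded on $H^1$, $H^2$ and $B^1$. Interpolating the same Dirichlet estimates gives the bound for $QR$. Korn's inequality follows from its local version in the same way.

On $\bH$, the operator $Q$ is $\nabla\Delta^{-1}\div$ applied to the reflection of $R$ with $R_1$ even and $R_2$ odd. So it is bounded on $\dot B^0$. We have $\p_2QR=Q\p_2R$ and $\p_2^2QR=Q(0,\p_2\div R)$. Normal derivatives are recovered from $\div QR=\div R$ and $\operatorname{curl}QR=0$. This proves the $\dot B^1$ and $\dot B^2$ bounds for $Q$. In a conformal frame $a_Z$ is multiplication by $\overline{Z'}$, which is unitary from the weighted $L^2$ space to $L^2$. Hence
\begin{equation}\label{Pconf}
\bP=(\overline{Z'})^{-1}(I-Q)\,\overline{Z'},
\end{equation}
and $\bP$ is bounded on $\dot B^1$.

Still in a conformal frame, let $z=Z(\zeta)$, $\p=\p_\zeta$ and $\bar\p=\p_{\bar\zeta}$. A divergence-free field $v$ with vorticity $\varpi$ has $\p_zv=i\varpi/2$. Put $S=2(\overline{Z'}/Z')\p_{\bar z}v$, so that $|S|\simeq|\Def_Zv|$. Equality of the mixed derivatives of $v$ reads
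\begin{equation}\label{mixed}
\p S-i\bar\p\varpi=-(Z''/Z')S.
\end{equation}
Since $|Z''/Z'|\le C/x_1$, Hardy's inequality bounds $\nabla\varpi$ in the dual of $\dot H^1_0(\bH)$ by $C\|S\|_{L^2}$. Ne\v cas' inequality on half-discs of radius tending to infinity then gives $\|\varpi\|_{L^2}\le C\|S\|_{L^2}$ for $v\in\mathcal H\cap H^1$. This is Korn's inequality, which is the first equivalence in (2).

\medskip\noindent{\bf Part 2: The spectral description of $B^0$.}
By Part 1,
\[
\|\Pi_j\bP f\|_{L^2}\le C\min(\|f\|_{L^2},2^{-j}\|f\|_{B^1}),\qquad \|\nabla\Pi_jv\|_{L^2}\le C2^j\|v\|_{L^2}.
\]
Interpolation gives the following bounds with the upper signs, and duality gives them with the lower signs:
\[
\|\Pi_j\bP f\|_{L^2}\le C2^{\mp j/4}\|f\|_{H^{\pm1/4}},\qquad \|\Pi_jv\|_{H^{\pm1/4}}\le C2^{\pm j/4}\|v\|_{L^2}.
\]
Real interpolation with indices $(1/2,1)$ now gives $\sum_j\|\Pi_j\bP f\|_{L^2}\le C\|f\|_{B^0}$ and $\|\Pi_jv\|_{B^0}\le C\|\Pi_jv\|_{L^2}$. By Korn's inequality $\cA+\iota$ has no kernel. This completes the proof of (1) and (2).

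\medskip\noindent{\bf Part 3: The Stokes estimate in a uniform frame.}
We use the classical local regularity theorem for the Stokes system with traction boundary conditions \cite{ADN,SS}: a weak solution with force in $H^m$ has velocity in $H^{m+2}$ and pressure in $H^{m+1}$ up to a smooth boundary, with the corresponding local estimate. Summing over patches and using the energy estimate, we see that $(\cA+1)^{-1}\bP$ maps $H^1$ to $H^3$. It also maps $(H^1)'$ to $H^1$. By interpolation it maps $B^0$ to $B^2$, and the equation then bounds $\nabla p$.

\medskip\noindent{\bf Part 4: The Stokes estimate in a conformal frame.}
Let $f=\cA v\in\dot B^0$. Part 3 applies to $Z$ on $\bH$ and gives $\nabla v\in B^1\subset\dot B^1$. The equation and the boundary condition then give $p\in\dot B^1$. It remains to prove the homogeneous estimate. By \eqref{mixed}, the functions $G=-p+i\varpi$ and $S$ solve
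\begin{equation}\label{flat}
\bar\p G=F_1,\qquad \p S-i\bar\p\Im G=F_2\quad\text{in }\bH,\qquad S+\Re G=0\quad\text{on }\p\bH,
\end{equation}
with $F_1=-\overline{Z'}f/2$ and $F_2=-(Z''/Z')S$.

For given $F=(F_1,F_2)$, the system \eqref{flat} can be solved explicitly. Extend $F$ by zero, and put $G_0=\bar\p^{-1}F_1$ and $S_0=\p^{-1}(F_2+i\bar\p\Im G_0)$ in the plane. Write the Poisson extension of $-(S_0+\Re G_0)|_{\p\bH}$ as $k_++\overline{k_-}$, with $k_\pm$ holomorphic. A solution is
\[
G=G_0+2k_+,\qquad S=S_0-2x_1\overline{k_+'}+\overline{k_-}-\overline{k_+}.
\]
It is the only solution in $\dot B^1$. Indeed, if $F=0$, then $G$ is holomorphic, and $S+x_1\overline{G'}+\overline G/2$ is bounded and antiholomorphic with boundary values $-G/2$. Reflection and Liouville's theorem give $G=S=0$. The standard bounds for singular integrals and Poisson extensions now yield
\begin{equation}\label{flatest}
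\|(G,S)\|_{\dot B^1}\le C\|F\|_{\dot B^0},\qquad \|\nabla(G,S)\|_{L^m}\le C_m\|F\|_{L^m}\quad(1<m<2).
\end{equation}

We claim that $\|(G,S)\|_{\dot B^1}\le C\|f\|_{\dot B^0}$, which implies (3). If not, there are solutions $(G_n,S_n)$ of norm one with $f_n\to0$, in frames $Z_n\to Z$. Multiplication by $Z''/Z'\in S^{-3}$ is compact from $\dot B^1$ to $L^{3/2}\cap H^{1/2}\subset\dot B^0$. By \eqref{flatest}, a subsequence converges in $\dot B^1$ to a solution $(G,S)$ of norm one with $f=0$. By \eqref{mixed}, it comes from a Stokes flow $v$ with no force and no traction.

For this solution $F_2\in L^m$ for all $m\in(1,2)$. So \eqref{flatest} and Sobolev's inequality give $S\in L^{m'}$ for all $m'>2$. Therefore
\[
\mathcal D(R):=\int_{\bH\cap\{|x|<R\}}|\Def_Zv|^2|Z'|^2dx\le C_\theta R^\theta\qquad\text{for all }\theta>0,\ R\ge1 .
\]
For large $R$, apply the inequalities of Korn and Poincar\'e on the half-annulus $R<|x|<2R$. After subtracting a rigid motion, we can write $v=\nabla_Z^\perp\psi$ with
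\[
\sum_{m\le2}R^{2m-4}\|\nabla^m\psi\|^2_{L^2(R<|x|<2R)}\le C(\mathcal D(2R)-\mathcal D(R)).
\]
Test the Stokes system with $\nabla_Z^\perp(\chi\psi)$, where $\chi$ is a cut-off between these radii. We obtain $\mathcal D(R)\le C(\mathcal D(2R)-\mathcal D(R))$. Unless $\mathcal D$ vanishes, it then grows at least like a fixed positive power of $R$, which is impossible. Hence $S=0$, and \eqref{flat} forces $G$ to be constant, so $G=0$. This contradiction proves the claim. \qed

\section{Proof of Lemma \ref{lem:fam}}\label{app:fam}
\noindent{\bf The shapes.}
For $\frac12\le k\le k_1:=\frac7{12}$ put
\[
b=\frac{32(2k-1)}{24k-8-11k^2},\qquad d=kb,\qquad \mathcal Z_k(\zeta)=\zeta+\frac b{\zeta+1}-\frac d{2(\zeta+1)^2}.
\]
The denominator of $b$ is positive, and $\p_kb$ has the sign of $22k^2-22k+8>0$. So $b$ increases from $0$ to $768/325<8/3$. We have
\[
(\zeta+1)^3\mathcal Z_k'=\zeta^3+3\zeta^2+(3-b)\zeta+c_0,\qquad c_0=1-b+d=\frac{53k^2-72k+24}{24k-8-11k^2}.
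\]
The last numerator decreases to $5/144$ at $k_1$. Thus $0<c_0\le1<3(3-b)$. By the Routh-Hurwitz criterion, $\mathcal Z_k'$ has no zeros in $\overline\bH$.

With $m=1+x_2^2$, we compute $\Im\mathcal Z_k(ix_2)=x_2(m^2-bm+d)/m^2$. At $k=k_1$ we have $b>7/3=4k_1$, so $b^2>4d$ and $b/2>1$. Choose $x_2>0$ with $m=b/2$. Then $\Im\mathcal Z_{k_1}(x_1+ix_2)$ is negative at $x_1=0$ and tends to $x_2$ as $x_1\to\infty$. It therefore vanishes at a nonreal point $\zeta\in\bH$. The coefficients are real, so $\mathcal Z_{k_1}(\zeta)=\mathcal Z_{k_1}(\bar\zeta)$, and $\mathcal Z_{k_1}$ overlaps.

\medskip\noindent{\bf The conserved quantities.}
Let $A=\mathcal Z_k'(1)=1-\frac b4+\frac d8>0$ and $B=\mathcal Z_k''(1)=\frac b4-\frac{3d}{16}$. The definitions of $b$ and $d$ give
\[
32\big((b-2d)A+\tfrac12dB\big)=32b-64d-8b^2+24bd-11d^2=0 .
\]
Hence the principal part of $\mathcal Z_k(-\zeta)\mathcal Z_k'(\zeta)$ at $\zeta=1$, its only pole in $\overline\bH$, is
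\[
-\frac{dA}{2(\zeta-1)^2}-\frac{bA+dB/2}{\zeta-1}=-\frac{dA}2\Big(\frac1{(\zeta-1)^2}+\frac4{\zeta-1}\Big).
\]
Let $k_0=\frac12+\ve_0$. Define $\lambda(k)>0$ on $[k_0,k_1]$ by requiring that $\lambda(k_0)=1$ and that $\lambda^2dA$ be constant. Put $F=\lambda\mathcal Z_k$ and $F^*(\zeta)=F(-\zeta)$. Then $F^*=\overline F$ on $\p\bH$, and $\p_k(F^*F')$ has no pole in $\overline\bH$. The frames
\[
Z_k(\zeta)=F(\zeta/\lambda)
\]
have property (1).

\medskip\noindent{\bf The flows.}
Consider the following rational functions, which are holomorphic on $\overline\bH$:
\[
\varphi=\tfrac12\p_kF,\qquad \varphi_z=\frac{\varphi'}{F'},\qquad \psi=-\frac{\p_k(F^*F')}{2F'}.
\]
In the variable $z=F(\zeta)$, the Goursat formulas
\[
v=\varphi-z\overline{\varphi_z}-\overline\psi,\qquad p=-4\Re\varphi_z
\]
define a Stokes flow, because $\Re\p_zv=0$ and $\Delta v=-4\overline{\varphi_{zz}}=\nabla p$. Its traction $-pn+2(\p_{\bar z}v)\bar n$ is $-2i$ times the arc-length derivative of $\varphi+z\overline{\varphi_z}+\overline\psi$. On $\p\bH$, the conjugate of this expression is
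\[
\frac{(\p_kF^*)F'+F^*\p_kF'}{2F'}+\psi=0 .
\]
So the traction vanishes, and $v=2\varphi=\p_kF$ on $\p\bH$.

Let $\alpha_k=\p_k\lambda/\lambda$. Expansion at infinity shows that $\varphi-\alpha_kF/2$ and $\psi-\alpha_kF$ belong to $S^{-1}$. Hence $v+\alpha_k\overline F\in S^{-1}$ and $p+2\alpha_k\in S^{-2}$. Set $(v_k,p_k)(\zeta)=(v,p)(\zeta/\lambda)$. Since $\p_kZ_k=(\p_kF)(\zeta/\lambda)-\alpha_k\zeta Z_k'$, property (2) follows. \qed

\end{document}
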